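\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
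\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{On the surjectivity of elliptic Soul\'e characters for almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the elliptic Soul\'e characters $\kappa_{\m}$ of an elliptic curve with complex multiplication by an imaginary quadratic field $K$ of class number one. For each index $\m \geq (2,2)$ allowed by the units of $K$, we prove that $\kappa_{\m}$ is surjective for all but finitely many split primes $p$. No hypothesis on class numbers is needed. The proof shows that a failure of surjectivity forces an Eisenstein congruence on a definite unitary group, in a weight and a level which do not depend on $p$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{1}

This paper concerns the Kummer characters which describe the Galois action on the metabelian quotient of the pro-$p$ fundamental group of a once-punctured CM elliptic curve. We fix the index of the character and let $p$ vary.

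Our model is the cyclotomic case. The Soul\'e characters $\kappa_{m}$ ($m \geq 3$ odd) are all surjective exactly when Vandiver's conjecture holds for $p$ \cite{IS}. A single $\kappa_{m}$ involves only one eigenspace of the class group, and for that eigenspace no conjecture is needed:

\begin{theorem}[Soul\'e \cite{So2}, see also Kurihara \cite{Ku}]\label{thm:cyc}
Let $m \geq 3$ be odd. For all but finitely many $p$, the $\cyc^{1-m}$-eigenspace of the class group of $\Q(\mu_{p})$ modulo $p$ is zero.
\end{theorem}

This rests on the finiteness of $K_{2m-2}(\Z)$. The corresponding finiteness for powers of an elliptic curve is not known.

\medskip

Let $K$ be an imaginary quadratic field of class number one, $E/K$ an elliptic curve with complex multiplication by $O_{K}$, and $p \geq 5$ a prime which splits as $\p\bar{\p}$ in $K$. Let $\chi_{1}, \chi_{2}$ be the characters of $G_{K}$ on $T_{\p}(E)$ and $T_{\bar{\p}}(E)$. For $\m=(m_{1},m_{2})$, put $\chi^{\m}=\chi_{1}^{m_{1}}\chi_{2}^{m_{2}}$ and $\Z_{p}(\m)=\Z_{p}(\chi^{\m})$. The \emph{elliptic Soul\'e characters}
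\[
\kappa_{\m} \colon G_{K(E[p^{\infty}])}^{\mathrm{ab}} \to \Z_{p}(\m)
\]
were introduced by Nakamura \cite{Na}, and we normalize them as in Ishii \cite{Is}. The relevant indices are those in
\[
I \coloneqq \{ \m \in \Z_{\geq 1}^{2} \setminus \{ (1,1) \} \mid m_{1} \equiv m_{2} \bmod \lvert O_{K}^{\times} \rvert \}.
\]
Let $K(p)$ be the ray class field of $K$ modulo $p$. In the range $\m \geq (2,2)$, the main theorem of \cite{Is} says the following.

\begin{theorem}[Ishii \cite{Is}]\label{thm:Ishii}
Consider the indices $\m \in I$ with $\m \geq (2,2)$.
\begin{enumerate}
\item The finiteness of $H^{2}_{\et}(O_{K}[\frac{1}{p}], \Z_{p}(\m))$ implies $\kappa_{\m} \neq 0$.
\item If $\m \equiv (1,1) \bmod p-1$, then $\kappa_{\m}$ is not surjective.
\item The remaining $\kappa_{\m}$ are all surjective exactly when $p$ does not divide the class number of $K(p)$ and only one prime of $K(p)$ lies above $\p$.
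\end{enumerate}
\end{theorem}

The finiteness in (1) is a case of a conjecture of Jannsen \cite{Ja}. The results on it in \cite{Ba} and \cite[Section 4.2]{Is} concern special twists, impose a regularity condition on $p$, or fix $p$ and vary the twist. More recently, Goto and Ishii factorized the diagonal characters $\kappa_{(m,m)}$ \cite{IG} and expressed the local restriction of $\kappa_{\m}$ by a $p$-adic $L$-value \cite{GI}. For $m_{1} \neq m_{2}$, we know of no earlier result giving the surjectivity of a fixed $\kappa_{\m}$ for infinitely many $p$.

Our main result is an elliptic counterpart of Theorem \ref{thm:cyc}. Let $A$ be the class group of $K(p)$ modulo $p$, and write $\one=(1,1)$.

\begin{theorem}\label{thm:main}
Let $\m \in I$ satisfy $\m \geq (2,2)$. For all but finitely many primes $p$ split in $K$, the following assertions hold.
\begin{enumerate}
\item The character $\kappa_{\m}$ is surjective.
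\item The $\chi^{\one-\m}$-eigenspace of $A$ is zero.
\item $H^{2}_{\et}(O_{K}[\frac{1}{p}], \Z_{p}(\m))=0$.
\end{enumerate}
\end{theorem}

The case $m_{1}=m_{2}$ follows from $K$-theory. For the other indices we may assume $m_{1}<m_{2}$ by symmetry, and the exceptional primes are controlled by the next theorem. Let $G$ be the definite unitary group in three variables attached to $K/\Q$, and let $D$ be the prime ramified in $K$. All but finitely many split primes are \emph{admissible} in the sense of Definition \ref{admissible}.

\begin{theorem}\label{thm:cong}
Let $\m=(a+1,b+1) \in I$ with $1 \leq a<b$, put $\psi=\chi_{1}^{a}\chi_{2}^{b}$, and let $p$ be admissible. Suppose that $\kappa_{\m}$ is not surjective. Then $G$ has an automorphic representation $\pi$ of infinitesimal character $(a,0,-b)$, unramified outside $D$ and with an Iwahori-fixed vector at $D$, whose Galois representation satisfies
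\[
\bar{\rho}_{\pi}^{\,\mathrm{ss}} \cong \bar{\psi} \oplus 1 \oplus \bar{\psi}^{-c}.
\]
\end{theorem}

There are only finitely many $\pi$ of this weight and level. Their Satake parameters are too small to be values of $\psi$, so each of them satisfies such a congruence for only finitely many $p$.

\begin{remark}
(1) The exceptional set in Theorem \ref{thm:main} has to depend on $\m$, by Theorem \ref{thm:Ishii} (2). We make no assertion about the primes in it.

(2) We expect Theorem \ref{thm:main} to hold for the indices $(m,1)$ and $(1,m)$ too, but we do not prove this. For them the triple $(a,0,-b)$ is singular, so it is not a weight of $G$.
\end{remark}

The proof of Theorem \ref{thm:cong} uses several known methods. We deform a nonsplit reducible representation as in Skinner--Wiles \cite{SW}, and we choose lattices as in Ribet \cite{Ri} and Bella\"iche--Chenevier \cite{BC1}. Our Taylor--Wiles primes are those of Clozel--Harris--Taylor \cite{CHT}, and we patch over a ring of pseudocharacters, cf.\ Newton--Thorne \cite{NT}. We raise the level by the method of Clozel \cite{Cl} and Bella\"iche--Graftieaux \cite{BG}, and we lower it using Taylor's congruence between types \cite{Ta}. The key step is Proposition \ref{irreducible}, by which our patched deformation space has only one component outside the endoscopic locus.

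\medskip

Section \ref{2} proves that the three assertions of Theorem \ref{thm:main} are equivalent and collects tools from Galois cohomology. In Section \ref{3} we choose auxiliary primes, and in Section \ref{4} we study the deformation space. Section \ref{5} shows that its main component is automorphic. Both theorems are proved in Section \ref{6}.

\section*{Notations}

{\bf Fields and characters.} We write $c$ for complex conjugation, $\eta$ for the quadratic character of $K/\Q$, and $\cyc=\chi^{\one}$ for the cyclotomic character, whose Hodge--Tate weight is taken to be $1$. For a character $\psi$ of $G_{K}$, we put $\psi^{c}(g)=\psi(cgc)$ and $\psi^{-c}=(\psi^{c})^{-1}$. We put $\Delta=\Gal(K(p)/\Q)$, a group of order prime to $p$. A subscript $K$ on a Galois group denotes the subgroup fixing $K$. Thus $\Delta_{K} \cong (\F_{p}^{\times})^{2}/O_{K}^{\times}$.

\medskip

{\bf Galois groups.} For a finite set $X$ of primes not dividing $pD$, let $\Gamma_{X}$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $K(p)$ unramified outside $p$ and $X$. We lift $\Delta$ to a subgroup of $\varprojlim_{X} \Gamma_{X}$ containing $c$. We choose each decomposition group $D_{v}$ so that $D_{v} \cap \Delta$ is a complement to its pro-$p$ part, and $D_{p}$ lies above $\p$.

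Since $K$ has class number one and $p \geq 5$, a pro-$p$ character of $G_{K}$ is determined by its restrictions to the groups of local units, and these may be prescribed freely. We use this without comment.

\medskip

{\bf Coefficients.} We fix a primitive $p$-th root of unity $\zeta$ and put $\cO=\Z_{p}[\zeta]$, with uniformizer $\varpi=(\zeta-1)/(\zeta+1)$. The letter $k$ denotes any finite extension of $\F_{p}$, and extension of scalars to $k$ is left implicit.

\section{Preliminaries on class groups and Selmer groups}\label{2}

\subsection{A criterion for a single index}

\begin{proposition}\label{criterion}
Let $\m \in I$, and assume $m_{1}, m_{2} \not\equiv 1$ and $\m \not\equiv (0,0)$ modulo $p-1$. Then the three assertions of Theorem \ref{thm:main} are equivalent for the prime $p$. They fail if and only if $H^{1}_{\et}(O_{K}[\frac{1}{p}], \F_{p}(\one-\m))$ has a nonzero class which is trivial at $\p$ and $\bar{\p}$.
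\end{proposition}

\begin{proof}
Let $\mathcal{E}$ be the unit group of $K(p)$ and $\mathcal{C}$ the subgroup of elliptic units. The $\chi^{\one-\m}$-eigenspace of $\mathcal{E}/\mathcal{E}^{p}$ is a line. By \cite[Section 5, in particular 5.2]{Is}, the image of $\mathcal{C}$ in this line is spanned by one explicit unit $\epsilon_{\m,1,\mathfrak{a}}$, and $\kappa_{\m}$ is surjective exactly when that image is nonzero. So (1) means that the $\chi^{\one-\m}$-eigenspace of $(\mathcal{E}/\mathcal{C}) \otimes \F_{p}$ vanishes. Rubin \cite[Theorem 3.3]{Ru} proved that corresponding $\Delta_{K}$-eigenspaces of $(\mathcal{E}/\mathcal{C}) \otimes \Z_{p}$ and of the $p$-class group have the same order. Hence (1) and (2) are equivalent.

The module $\F_{p}(\one-\m)$ is ramified at $\p$ and at $\bar{\p}$. Therefore $\Hom_{\Delta_{K}}(A, \F_{p}(\one-\m))$ is the group of classes described in the last assertion, and the local $H^{2}$ of $\F_{p}(\m)$ vanishes at both primes. By Poitou--Tate duality this group of classes is dual to $H^{2}_{\et}(O_{K}[\frac{1}{p}], \F_{p}(\m))=H^{2}_{\et}(O_{K}[\frac{1}{p}], \Z_{p}(\m))/p$.
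\end{proof}

\begin{theorem}[Quillen \cite{Qu}, Borel \cite{Bo}, Soul\'e \cite{So1}]\label{Ktheory}
For $i \geq 2$, the group $K_{2i-2}(O_{K})$ is finite. If $p>i$, it surjects onto $H^{2}_{\et}(O_{K}[\frac{1}{p}], \Z_{p}(i))$.
\end{theorem}

\subsection{The residual representation}

From now until the proof of Theorem \ref{thm:cong}, we fix $a$, $b$ and $\psi$ as in that theorem and put $n=a+b$. Then $b \geq 3$, and $n \geq 4$ is even. We have $\psi\psi^{c}=\cyc^{n}$. On inertia at $\p$ we have $\psi=\cyc^{a}$ and $\psi^{-c}=\cyc^{-b}$.

Let $J$ be the antidiagonal matrix with entries $1$, and let $\mathcal{G}=\GL_{3} \rtimes \{1,j\}$, where $jgj^{-1}=J\,{}^{t}g^{-1}J$. Define $\bar{r} \colon \Delta \to \mathcal{G}(\F_{p})$ by
\[
\bar{r}|_{\Delta_{K}}=\diag(\bar{\psi}, 1, \bar{\psi}^{-c}), \qquad \bar{r}(c)=j.
\]

\begin{definition}\label{admissible}
A split prime $p$ is \emph{admissible} if the following conditions hold.
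\begin{enumerate}
\item $p>2n+2$.
\item $p$ divides neither $\#K_{2n-2}(O_{K})$ nor $\#K_{2n}(O_{K})$.
\item No ratio of two (possibly equal) eigenvalues of $\bar{r}(\mathrm{Frob}_{\mathfrak{d}})$ is $D$, where $\mathfrak{d}$ is the prime of $K$ above $D$.
\end{enumerate}
\end{definition}

The ratios in (3) are reductions of fixed elements of $K$ of absolute value $1$, $D^{\pm n/2}$ or $D^{\pm n}$. As $n \geq 4$, only finitely many split primes are inadmissible. We assume that $p$ is admissible.

Write $\g=M_{3}(\F_{p})=\bigoplus_{i=-2}^{2} \g_{i}$, where $\g_{i}$ consists of the matrices supported on the entries $(s,s+i)$. Under $\bar{r}$ we have
\[
\g_{\pm 1}=\mathrm{Ind}_{K}^{\Q}\,\bar{\psi}^{\pm 1}, \qquad \g_{\pm 2}=\eta(\pm n), \qquad \g_{0}=\F_{p} \oplus \eta \oplus \eta .
\]
Since $p>2n+2$, the six modules $\g_{\pm 1}, \g_{\pm 2}, \F_{p}, \eta$ and their twists by $\F_{p}(1)$ are absolutely simple and pairwise nonisomorphic.

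We call the entries in $\g_{\pm 1}$ \emph{odd} and the others \emph{even}. A matrix whose odd entries vanish is \emph{block diagonal}. It consists of a middle entry and an outer $2 \times 2$ block.

All $\mathcal{G}$-valued representations are normalized to agree on $\Delta$ with the Teichm\"uller lift of $\bar{r}$, and all cocycles are normalized to vanish on $\Delta$. Let $\iota_{1}, \iota_{2}, \iota_{3} \in \Z_{p}[\Delta_{K}]$ be the idempotents of the three diagonal characters. They act as the diagonal matrix units. At $p$ we use the following condition on a representation $\rho$.

\begin{itemize}
\item[$(\mathrm{L}_{p})$] The restriction $\rho|_{D_{p}}$ is upper triangular, and its first two diagonal characters are $\cyc^{a}$ and $1$ on inertia. If $a=1$, the $(1,2)$-entry also vanishes on the subgroup fixing $\Q_{p}^{\mathrm{ur}}$ and all $p$-power roots of its units.
\end{itemize}

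The third diagonal character is unrestricted. This condition is formally smooth. Indeed, the characters on the entries above the diagonal have $H^{0}=H^{2}=0$, except possibly for the $(1,2)$-entry when $a=1$. There we have imposed the finite flat condition, which is smooth and gives a one-dimensional space of classes \cite[2.4]{Ki}. We use the same name $(\mathrm{L}_{p})$ for the linearized condition on cocycles.

\subsection{Two consequences of global duality}

Let $M$ be a finite $k[G_{\Q}]$-module with local conditions $L_{v} \subset H^{1}(\Q_{v},M)$. Where no condition is specified, we take the unramified one. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} reads
\begin{equation}\label{GW}
h^{1}_{L}(M)-h^{1}_{L^{\perp}}(M^{*}(1))=h^{0}(M)-h^{0}(M^{*}(1))-\dim M^{c}+\sum_{v<\infty} \bigl( \dim L_{v}-h^{0}(\Q_{v},M) \bigr).
\end{equation}
The two global $h^{0}$ vanish in all our applications. For $(\mathrm{L}_{p})$, each of the entries $(1,2)$, $(2,3)$, $(1,3)$ and $(3,3)$ contributes $1$ to the local term at $p$, and the others contribute $0$.

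We also use the usual obstruction theory, cf.\ \cite[2.2--2.3]{CHT}.

\begin{itemize}
\item[(Ob)] Suppose that a homomorphism from $G_{\Q}$ to a finite group is to be lifted through an extension with kernel $M \otimes N$, where $N$ is a vector space, and that local lifts are given, almost all unramified. We seek a global lift which differs from them by classes in $L_{v} \otimes N$. The obstruction is functorial and lies in $H^{2}_{L}(M) \otimes N$, where $\dim H^{2}_{L}(M)=h^{1}_{L^{\perp}}(M^{*}(1))$.
\end{itemize}

\begin{lemma}\label{Tate}
We have $\dim H^{1}(\Gamma_{\emptyset}, \g_{2})=1$ and $H^{1}(\Gamma_{\emptyset}, \g_{2}(1))=0$. In particular, the dual Selmer group of $\g_{-2}$ with the zero condition at $p$ vanishes.
\end{lemma}

\begin{proof}
By Theorem \ref{Ktheory} and admissibility, $H^{2}_{\et}(O_{K}[\frac{1}{p}], \F_{p}(i))=0$ for $i=n, n+1$. The character $\g_{2}$ is odd and $\g_{2}(1)$ is even, so the assertion follows from the global Euler characteristic formula.
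\end{proof}

\section{Auxiliary primes}\label{3}

In Sections \ref{3}--\ref{5} we assume that $\kappa_{\m}$ is not surjective. By Proposition \ref{criterion} and Shapiro's lemma, there is a nonzero $x_{0} \in H^{1}(\Gamma_{\emptyset}, \g_{-1})$ vanishing on $D_{p}$. By (Ob) and Lemma \ref{Tate}, it extends to a representation
\[
\bar{\rho}_{1}=\exp(x_{0}+\beta_{1})\,\bar{r} \colon \Gamma_{\emptyset} \to \mathcal{G}(\F_{p}),
\]
where the cochain $\beta_{1}$ has values in $\g_{-2}$ and vanishes on $D_{p}$. As $\g_{-1}$ is simple and $[\g_{-1},\g_{-1}]=\g_{-2}$, the image contains all lower unipotent matrices. By \eqref{GW}, there is also a nonzero $y_{0} \in H^{1}(\Gamma_{\emptyset}, \g_{1})$ satisfying $(\mathrm{L}_{p})$.

\subsection{The primes $\ell_{1}$ and $\ell_{0}$}

The element $\sigma_{1}=(1,-1)c$ of $\Delta$ has order two and fixes $\mu_{p^{\infty}}$. The centralizer of its image in $\GL_{3}$ is an orthogonal group. Its Lie algebra $\g^{\sigma_{1}} \cong \mathfrak{so}_{3}$ is the sum of one line in each of $\g_{1}$, $\g_{0}$ and $\g_{-1}$.

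Choose a prime $\ell_{1}$ with Frobenius $\sigma_{1}$ in the extension of $K(p)(\mu_{p^{2}})$ cut out by $\bar{\rho}_{1}$ and $y_{0}$. It is inert in $K$ and congruent to $1$ modulo $p^{2}$, and $x_{0}$, $y_{0}$ vanish on $D_{\ell_{1}}$. The group $D_{\ell_{1}}$ is generated by the central element $\sigma_{1}$, a generator $\gamma_{1}$ of inertia, and a Frobenius element $\phi_{1}$ over $K$. In particular, cocycles take $\sigma_{1}$-invariant values on $D_{\ell_{1}}$.

We call $\sigma \in \Delta_{K}$ \emph{separating} if it fixes $\mu_{p}$ and $\bar{\psi}(\sigma) \neq 1$. Then $\bar{r}(\sigma)=\diag(\alpha,1,\alpha)$ with $\alpha \neq 1$. Such elements exist because $a \neq b$, and we fix one, $\sigma_{0}$. If a prime $v$ has separating Frobenius, then $D_{v} \cap \Delta$ is central in $D_{v}$. Hence our representations are block diagonal on $D_{v}$, and the odd entries of cocycles vanish there.

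For $y \in H^{1}(\Gamma_{\{\ell_{1}\}}, \g_{1})$, let $M_{y}$ be the space $\g_{-2} \oplus \g_{-1}$ with the action $g(B,X)=(gB,\ gX+[y(g),gB])$.

\begin{lemma}\label{l0}
There is a prime $\ell_{0}$ with Frobenius $\sigma_{0}$ in $\Delta$ which has the following properties. Here $\phi_{0}$ is a Frobenius element at $\ell_{0}$.
\begin{enumerate}
\item $\ell_{0} \not\equiv 1 \bmod p^{2}$, and $\ell_{1}$ is not a $p$-th power modulo $\ell_{0}$.
\item Neither $\beta_{1}$ nor a generator of $H^{1}(\Gamma_{\emptyset}, \g_{2})$ vanishes at $\phi_{0}$.
\item For every $y$, all classes in $H^{1}(\Gamma_{\{\ell_{1}\}}, M_{y}^{*}(1))$ are trivial at $\ell_{0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are conditions on Frobenius in five finite $p$-extensions of $K(p)$. In the order listed, their Galois groups have $\Delta$-composition factors in
\[
\{\F_{p}\}, \quad \{\F_{p}(1)\}, \quad \{\g_{-1},\g_{-2}\}, \quad \{\g_{2}\}, \quad \{\g_{1},\g_{1}(1),\g_{2}(1)\}.
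\]
These sets are disjoint, so the extensions are linearly disjoint. Each of the first four groups has a nontrivial central element commuting with $\sigma_{0}$. Apply Chebotarev's theorem to the product of $\sigma_{0}$ and these four elements. In the fifth extension the Frobenius then has order prime to $p$, which gives (3).
\end{proof}

Put $\Gamma_{0}=\Gamma_{\{\ell_{0},\ell_{1}\}}$ and let $\gamma_{0}$ generate inertia at $\ell_{0}$. By \eqref{GW} and Lemma \ref{Tate}, the classes in $H^{1}(\Gamma_{0}, \g_{-2})$ vanishing on $D_{p}$ form a line, and its nonzero elements are ramified at $\ell_{0}$. Let $\beta$ be the element with $\beta(\gamma_{0})_{31}=1$, and put
\[
\bar{\rho}_{0}=(1+\beta)\,\bar{r} \colon \Gamma_{0} \to \mathcal{G}(\F_{p}).
\]
This is the representation that we shall deform. The odd part $V=\g_{1} \oplus \g_{-1}$ of its adjoint representation is a nonsplit extension of $\g_{1}$ by $\g_{-1}$.

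Let $V'$ be one of $V$, $\g_{1}$, $\g_{-1}$. Evaluation at $\phi_{1}$ and $\gamma_{1}$ identifies $H^{1}(D_{\ell_{1}},V')$ with $k^{2} \otimes V'^{\sigma_{1}}$. For a subspace $\Lambda \subset k^{2}$, let $H_{\Lambda}(V') \subset H^{1}(\Gamma_{0},V')$ be the Selmer group defined by $(\mathrm{L}_{p})$ and by $\Lambda \otimes V'^{\sigma_{1}}$. Let $h^{\perp}_{\Lambda}(V')$ be the dimension of the dual Selmer group. By \eqref{GW},
\begin{equation}\label{Euler}
\dim H_{\Lambda}(V)-h^{\perp}_{\Lambda}(V)=2\dim \Lambda-2, \qquad \dim H_{\Lambda}(\g_{-1})-h^{\perp}_{\Lambda}(\g_{-1})=\dim \Lambda-2.
\end{equation}

\begin{lemma}\label{exact}
For every $\Lambda$, the sequence $0 \to H_{\Lambda}(\g_{-1}) \to H_{\Lambda}(V) \to H_{\Lambda}(\g_{1}) \to 0$ is exact. In particular, $y_{0}$ lifts to $H_{0}(V)$.
\end{lemma}

\begin{proof}
Only the surjectivity needs proof. Let $y \in H_{\Lambda}(\g_{1})$. It is unramified at $\ell_{0}$. Consider $M_{y}$ with the zero conditions at $p$ and $\ell_{1}$. By Lemma \ref{l0} (3), removing the condition at $\ell_{0}$ does not change the dual Selmer group. So \eqref{GW} gives a Selmer class ramified at $\ell_{0}$. After scaling, it is a cocycle $(\beta,x')$ which vanishes on $D_{p}$ and $D_{\ell_{1}}$. Put $x=x'+[\beta,y]$, the bracket being taken pointwise. Then
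\[
x(gh)=x(g)+gx(h)+[\beta(g),gy(h)],
\]
so $(y,x)$ is a cocycle with values in $V$. Since $x$ vanishes on $D_{p}$ and $D_{\ell_{1}}$, this cocycle lies in $H_{\Lambda}(V)$.
\end{proof}

\subsection{Taylor--Wiles primes}

Let $F$ be the extension of $K(p)$ cut out by $\beta$ and by all classes in $H^{1}(\Gamma_{0},V)$. Let $F'$ be the maximal abelian extension of $F$ of exponent $p$ unramified outside $pD\ell_{0}\ell_{1}$. Let $Q$ be the finite set of elements of $\Gal(F'(\mu_{p^{\infty}})/K(\mu_{p^{\infty}}))$ with separating image in $\Delta$, and put $s=\#Q$.

For each $N \geq 1$ and each element of $Q$, choose a prime having that element as Frobenius in $F'(\mu_{p^{N}})$. We take these primes distinct, and obtain a set $Q_{N}$ of $s$ split primes congruent to $1$ modulo $p^{N}$. Put $\Gamma_{N}=\Gamma_{\{\ell_{0},\ell_{1}\} \cup Q_{N}}$, and let $\gamma_{v}$ generate inertia at $v \in Q_{N}$.

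Let $\Theta \cong k^{s}$ be the space of classes in $H^{1}(\Gamma_{N},\eta)$ unramified outside $Q_{N}$. For $\vartheta \in \Theta$, let $V_{\vartheta}$ be the odd part of the adjoint representation of $(1+\epsilon\vartheta\iota_{2})\bar{\rho}_{0}$ over the dual numbers $k[\epsilon]$. Given a nonzero $u \in H_{k^{2}}(V)$, let $\Theta_{\Lambda}(u)$ be the space of those $\vartheta$ for which $u$ lifts to a cocycle $u+\epsilon u'$ in $V_{\vartheta}$ which satisfies $(\mathrm{L}_{p})$ and has $u'|_{D_{\ell_{1}}} \in \Lambda \otimes V^{\sigma_{1}}$. Finally, put $V_{u}=\g_{-1}$ if $u$ has values in $\g_{-1}$, and $V_{u}=V$ otherwise.

\begin{proposition}\label{TW}
The codimension of $\Theta_{\Lambda}(u)$ in $\Theta$ is $h^{\perp}_{\Lambda}(V_{u})$.
\end{proposition}

\begin{proof}
By Lemma \ref{exact}, we may require $u'$ to have values in $V_{u}$. Let $\epsilon'$ be a second dual number, and let $\mathfrak{n}_{u}$ be the submodule $\epsilon' V_{u} \oplus k\iota_{2}$ of the adjoint representation of $(1+\epsilon' u)\bar{\rho}_{0}$. It is an extension
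\[
0 \to V_{u} \to \mathfrak{n}_{u} \to \eta \to 0,
\]
and its cocycles correspond to the pairs $(\vartheta, u+\epsilon u')$. Impose the stated conditions at $p$ and $\ell_{1}$, require $\vartheta$ to be unramified outside $Q_{N}$, and impose nothing at $Q_{N}$. As $(\mathrm{L}_{p})$ is smooth, each local term of \eqref{GW} for $\mathfrak{n}_{u}$ is the sum of those for $V_{u}$ and $\eta$.

We claim that the dual Selmer group of $\mathfrak{n}_{u}$ is zero. Granting this, the Selmer group has dimension $\dim H_{\Lambda}(V_{u})-h^{\perp}_{\Lambda}(V_{u})+s$. It is an extension of $\Theta_{\Lambda}(u)$ by $H_{\Lambda}(V_{u})$, so the proposition follows.

The extension class of $\mathfrak{n}_{u}$ is $[u,\iota_{2}]$, which stays nonzero in the unique simple quotient of $V_{u}$. Hence $\eta$ is the only simple quotient of $\mathfrak{n}_{u}$, and every nonzero submodule of $\mathfrak{n}_{u}^{*}(1)$ contains the line $\eta(1)$. Let $\xi$ be a nonzero dual Selmer class. It factors through $\Gal(F'/\Q)$.

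The composition factors of $\Gal(F(\mu_{p^{\infty}})/K(p))$ are among $\g_{\pm 1}, \g_{-2}, \F_{p}$, while those of $\mathfrak{n}_{u}^{*}(1)$ are among $\g_{\pm 1}(1), \eta(1)$. Thus $H^{1}(F(\mu_{p^{\infty}})/\Q, \mathfrak{n}_{u}^{*}(1))=0$. So the values of $\xi$ on $G_{F(\mu_{p^{\infty}})}$ span a nonzero submodule, which contains $\eta(1)$.

On the other hand, $(\sigma_{0}-1)\mathfrak{n}_{u}^{*}(1)$ is a complement to $\eta(1)$. We can therefore find $g \in G_{F(\mu_{p^{\infty}})}$ with $\xi(g\sigma_{0}) \notin (\sigma_{0}-1)\mathfrak{n}_{u}^{*}(1)$. Then $\xi$ is nontrivial at the prime of $Q_{N}$ attached to $g\sigma_{0}$. This contradicts the dual local condition there.
\end{proof}

\section{The patched deformation space}\label{4}

\subsection{Passing to the limit}

The groups $\Gamma_{N}$ have a bounded number of generators. Choose a semidirect product $\mathcal{F}$ of a finitely generated pro-$p$ group with $\Delta$, and surjections $\mathcal{F} \to \Gamma_{N}$ which are the identity on $\Delta$. By compactness, we pass to a subsequence along which the following data converge: the kernels, the induced maps $\mathcal{F} \to \Gamma_{0}$, and lifts to $\mathcal{F}$ of generators of the $D_{v}$ for $v \in \{p,\ell_{0},\ell_{1}\} \cup Q_{N}$. Here convergence means eventual constancy modulo every open normal subgroup.

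Let $\Gamma$ be the quotient of $\mathcal{F}$ by the limit of the kernels. It has subgroups $D_{v}$ for $v \in \{p,\ell_{0},\ell_{1}\} \cup Q$. For a given finite group and large $N$, homomorphisms to that group from $\Gamma$ and from $\Gamma_{N}$ are the same. Thus (Ob) and Proposition \ref{TW} apply to $\Gamma$.

Let $P$ be the complete local $\cO$-algebra carrying the universal three-dimensional pseudocharacter $\tr$ of $\mathcal{F}_{K}$ which lifts that of $\bar{r}$. It is Noetherian and topologically generated by the values of $\tr$ \cite{Ch}. Let $\gamma_{p}$ be an element of inertia at $p$ with $\cyc(\gamma_{p})=1+p$. We define elements of $P$ by
\begin{gather*}
T=(1+p)^{b}\tr(\iota_{3}\gamma_{p})-1, \qquad \tau_{v}=\tr(\iota_{2}\gamma_{v})-1 \quad (v \in Q), \\
\delta_{0}=\prod_{i \neq i'}(\alpha_{i}-\ell_{0}\alpha_{i'}), \qquad \delta_{1}=\tr(\phi_{1})-(\ell_{1}^{2}+1+\ell_{1}^{-2}),
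\end{gather*}
where the $\alpha_{i}$ are the roots of the characteristic polynomial of $\phi_{0}$. Put $\tau=(\tau_{v})_{v \in Q}$ and $S=\cO[[T,\tau]]$, a ring of dimension $s+2$.

Fix an ordering $(\zeta_{1},\zeta_{2},\zeta_{3})$ of $\{\zeta,1,\zeta^{-1}\}$. Besides $(\mathrm{L}_{p})$, we consider the following conditions.

\begin{itemize}
\item[$(\mathrm{L}_{0})$] The middle entry of $\rho(\gamma_{0})$ is $\zeta_{2}$, and its outer block has characteristic polynomial $(X-\zeta_{1})(X-\zeta_{3})$.
\item[$(\mathrm{L}_{1})$] The characteristic polynomial of $\rho(\gamma_{1})$ is $(X-\zeta)(X-1)(X-\zeta^{-1})$.
\item[$(\mathrm{L}_{Q})$] The outer block of $\rho(\gamma_{v})$ is trivial for all $v \in Q$.
\end{itemize}

\begin{definition}
Let $R$ be the complete local $\cO$-algebra classifying the lifts $\rho$ of $\bar{\rho}_{0}$ to representations of $\Gamma$ which satisfy these four conditions and $\rho(\gamma_{0})_{31}=1$.
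\end{definition}

The trace gives a map $P \to R$. Conjugation by $\diag(1,-1,1)$ defines an involution of $R$, so we can speak of even and odd elements.

The conditions $(\mathrm{L}_{0})$ and $(\mathrm{L}_{1})$ force $\rho(\gamma_{i})^{p}=1$. Hence the tame relation at $\ell_{i}$ says that $\rho(\gamma_{i})$ and $\rho(\phi_{i})$ commute. The outer block of $\bar{\rho}_{0}(\gamma_{0})$ is regular, so $(\mathrm{L}_{0})$ is smooth, with local term $0$ in \eqref{GW}. The condition $(\mathrm{L}_{Q})$ is smooth on any given Artinian ring once $N$ is large, with local term $1$ at each prime.

At $\ell_{1}$, let $\Phi, \Sigma \in \mathfrak{so}_{3}$ be the images of $\rho(\phi_{1}), \rho(\gamma_{1})$ under the Cayley transform $g \mapsto (g-1)(g+1)^{-1}$. Choose coordinates $W^{+}, W^{0}, W^{-}$ on $\mathfrak{so}_{3}$ along the three graded lines, so that $W$ has eigenvalues $0$ and $\pm\sqrt{q(W)}$ with $q(W)=(W^{0})^{2}+W^{+}W^{-}$. The local lifts satisfying $(\mathrm{L}_{1})$ are then classified by
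\[
R_{1}=\cO[[\Phi,\Sigma]]/\bigl(\Phi \wedge \Sigma,\ q(\Sigma)-\varpi^{2}\bigr).
\]

\begin{lemma}\label{presentation}
Put $g=\dim H_{0}(V)$. Then $R \cong R_{1}[[\tau, u_{1}, \dots, u_{g}]]/(f_{1}, \dots, f_{g+2})$, where the $u_{i}$ and the $f_{i}$ are odd.
\end{lemma}

\begin{proof}
The tangent space of $R$ over $R_{1}$ is the Selmer group of $\g$ with the zero condition at $\ell_{1}$. Its odd part is $H_{0}(V)$. We claim that its even part is $\Theta$.

Let $\rho$ be a block diagonal lift to $k[\epsilon]$ which is constant on $D_{\ell_{1}}$. After subtracting an element of $\Theta$, we may assume that it is unramified at $Q$. By $(\mathrm{L}_{0})$, the matrix $\rho(\gamma_{0})$ is lower triangular. So is $\rho(\phi_{0})$, which commutes with it. Thus the $(1,3)$-entry gives a class in $H^{1}(\Gamma_{\emptyset},\g_{2})$ trivial at $\ell_{0}$, and this is zero by Lemma \ref{l0} (2).

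Hence $\rho$ is lower triangular, with diagonal characters $\Psi_{1}, \Psi_{2}, \Psi_{3}=\Psi_{1}^{-c}$. We have $\Psi_{1}/\Psi_{3}=\cyc^{n}(1+\epsilon\nu)$, where $\nu$ is an additive character of $G_{\Q}$ of conductor dividing $p^{2}\ell_{0}$ and $\nu(\ell_{1})=0$. Since $\ell_{1} \equiv 1 \bmod p^{2}$ and $\ell_{1}$ is not a $p$-th power modulo $\ell_{0}$, the character $\nu$ is unramified at $\ell_{0}$. So $\rho(\gamma_{0})$ has diagonal entries $1$. Commutation with $\rho(\phi_{0})$ now gives $\nu(\ell_{0})=0$, and then $\nu=0$ because $\ell_{0} \not\equiv 1 \bmod p^{2}$.

Together with $(\mathrm{L}_{p})$, this shows that the first-order parts of the $\Psi_{i}$ are unramified everywhere, hence zero. Finally, the first-order part of the $(3,1)$-entry is a multiple of $\beta$, and it vanishes since $\rho(\gamma_{0})_{31}=1$. This proves the claim.

For the even part of $\g$, the terms of \eqref{GW} at $p$, $\infty$, $\ell_{1}$ and $Q$ are $2$, $-1$, $-1$ and $s$. So the even dual Selmer group is zero. The odd one has dimension $g+2$ by \eqref{Euler}. Choose an equivariant surjection $R_{1}[[\tau,u_{1},\dots,u_{g}]] \to R$. By (Ob), the dual of the space of minimal relations embeds equivariantly into $H^{2}_{L}(\g)$. Hence $g+2$ odd relations suffice.
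\end{proof}

\subsection{Irreducibility}

Let $\uu=(u_{1},\dots,u_{g},\Phi^{\pm},\Sigma^{\pm})$ be the ideal generated by the odd elements of $R$. Its zero locus is the locus of block diagonal representations.

\begin{proposition}\label{irreducible}
The primes of $R$ not containing $\uu$ lie in one irreducible closed subset of $\Spec R$ of dimension at most $s+2$.
\end{proposition}

\begin{proof}
We construct an irreducible scheme which is projective over $R$. Lift the $f_{i}$ to odd elements of $\mathcal{R}=\cO[[\Phi,\Sigma,\tau,u_{1},\dots,u_{g}]]$. In $\mathbb{P}^{1}_{\mathcal{R}}$, consider the subscheme $\lambda_{1}\Phi=\lambda_{0}\Sigma$. On either standard chart we can write $(\Phi,\Sigma)=(\lambda_{0}W,\lambda_{1}W)$. Blow up the ideal $\uu=(u_{1},\dots,u_{g},W^{+},W^{-})$, and let $t$ be a local equation of the exceptional divisor. Let $\mathcal{Y}$ be the closed subscheme of the blow-up defined by
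\[
f_{i}/t=0 \quad (1 \leq i \leq g+2), \qquad \lambda_{1}^{2}\,q(W)=\varpi^{2}.
\]
Its image in $\Spec R$ is closed and contains every prime not containing $\uu$. It suffices to show that $\mathcal{Y}$ is irreducible of dimension $s+2$.

At a closed point, the blow-up has as regular parameters $\varpi$, $W^{0}$, $t$, $\tau$, a coordinate $\lambda$ on $\mathbb{P}^{1}$, and $g+1$ coordinates on the exceptional projective space. Since there are $g+3$ equations, every component of $\mathcal{Y}$ has dimension at least $s+2$ at each of its closed points.

The odd tangent space of $R$ is $H_{k^{2}}(V)$. So the $k$-points of the closed fibre of $\mathcal{Y}$ are the pairs $(\Lambda,[u])$, where $\Lambda \subset k^{2}$ is a line and $0 \neq u \in H_{\Lambda}(V)$. Call such a point \emph{good} if $V_{u}=V$. On the locus $\varpi=W^{0}=t=0$, the equations $f_{i}/t=0$ are linear in the projective coordinates. They describe the odd first-order deformations of $\bar{\rho}_{0}$ with its middle character twisted according to $\tau$. Their derivatives in $\tau$ are therefore computed by Proposition \ref{TW}.

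\medskip

\emph{Step 1: a good point lies on exactly one component, which has dimension $s+2$.} The derivative of $(f_{i}/t)_{i}$ with respect to $\tau$ has kernel $\Theta_{0}(u)$. By Proposition \ref{TW}, its rank is $h^{\perp}_{0}(V)=g+2$. So these equations can be solved for $g+2$ of the $\tau_{v}$. Over an unramified extension of $\cO$, the completed local ring of $\mathcal{Y}$ is then the power series ring in the other parameters modulo
\[
\lambda_{1}^{2}\bigl((W^{0})^{2}+t^{2}w^{+}w^{-}\bigr)-\varpi^{2}, \qquad w^{\pm}=W^{\pm}/t.
\]
Each of $\lambda_{1}, w^{+}, w^{-}$ is a unit or one of the parameters. This ring has dimension $s+2$.

Adjoin an element $z$ with $z^{2}=q(W)$ and $\lambda_{1}z=\varpi$. The resulting finite algebra surjects onto the spectrum of our ring. It has the form
\[
C[W^{0}]/\bigl((W^{0})^{2}-(z^{2}-t^{2}w^{+}w^{-})\bigr),
\]
where $C$ is the power series ring in $z$ and the parameters other than $W^{0}$, modulo $\varpi-\lambda_{1}z$. The ring $C$ is regular, and $z$, $t$ and the nonunits among $w^{\pm}$ are part of a regular system of parameters.

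Suppose that $z^{2}-t^{2}w^{+}w^{-}=h^{2}$ in $C$. Then $z-h$ and $z+h$ are nonunits dividing $t^{2}w^{+}w^{-}$. By unique factorization, their sum $2z$ lies in the ideal generated by $t$ and the nonunits among $w^{\pm}$, which is impossible. Hence the algebra is a domain, and Step 1 follows.

\medskip

\emph{Step 2: every component contains a good point.} By properness, a component $\mathcal{Y}'$ contains some point $(\Lambda,[u])$. Suppose that $u \in H_{\Lambda}(\g_{-1})$, and put $d=\dim H_{\Lambda}(\g_{-1})$. We work locally at this point.

The three equations $\lambda=W^{0}=t=0$ force $\varpi=0$ set-theoretically. Consider the subscheme $\lambda=W^{0}=t=\varpi=0$ of $\mathcal{Y}$. Its tangent space projects onto $\Theta_{\Lambda}(u)$, which has dimension $s-d-1$ by Proposition \ref{TW} and \eqref{Euler}. Inside this subscheme, the ideal $(\tau)$ cuts out the smooth scheme $\mathbb{P}(H_{\Lambda}(V))$. That ideal is therefore generated by $s-d-1$ elements.

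Altogether, $s+2-d$ equations cut out $\mathbb{P}(H_{\Lambda}(V))$ set-theoretically in $\mathcal{Y}$. Its intersection with $\mathcal{Y}'$ thus has dimension at least $d$. Since $\mathbb{P}(H_{\Lambda}(\g_{-1}))$ has dimension $d-1$, this intersection contains a good point.

\medskip

\emph{Step 3: the good locus is connected.} Let $u^{*} \in H_{0}(V)$ lift $y_{0}$, as in Lemma \ref{exact}. For each $\Lambda$, the good points above $\Lambda$ form an open subset of $\mathbb{P}(H_{\Lambda}(V))$ containing $[u^{*}]$. These subsets are joined by the line $\mathbb{P}^{1} \times \{[u^{*}]\}$.

\medskip

By Steps 1 and 3, only one component meets the good locus. By Step 2, there is no other component.
\end{proof}

\subsection{A family of reducible representations}

\begin{lemma}\label{delta}
Consider a diagonal lift of $\bar{r}$ to a complete local domain of characteristic $p$ which satisfies the four local conditions. Let $\Psi_{1},\Psi_{2},\Psi_{3}$ be its characters. Then $\Psi_{1}(\phi_{0})-\Psi_{3}(\phi_{0})$ is a unit multiple of $T$. If $T \neq 0$ in this domain, then $\delta_{0}\delta_{1} \neq 0$ in it.
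\end{lemma}

\begin{proof}
The character $\Psi_{1}$ is unramified outside $p$. So $\Psi_{1}/\Psi_{3}=\Psi_{1}\Psi_{1}^{c}$ factors through the cyclotomic extension, and by $(\mathrm{L}_{p})$ its value at $\gamma_{p}$ is $(1+T)^{-1}$. It follows that
\[
(\Psi_{1}/\Psi_{3})(\phi_{0})=(1+T)^{n_{0}}, \qquad \Psi_{1}(\phi_{1})=\Psi_{3}(\phi_{1})^{-1}=(1+T)^{n_{1}}, \qquad n_{i}=-\frac{\log \ell_{i}}{\log(1+p)}.
\]
Here $n_{0}$ is a unit and $n_{1} \neq 0$. Moreover $\Psi_{2}(\phi_{1})=1$, and $\Psi_{2}(\phi_{0})$ differs residually from the other two eigenvalues of $\phi_{0}$. Both assertions follow.
\end{proof}

The next proposition is the step in which the class $x_{0}$ is essential.

\begin{proposition}\label{family}
There is a map $R \to \cO[[t]]$ which does not kill $\uu$ and has the following properties. The corresponding representation is lower triangular, the induced map $\cO[[T]] \to \cO[[t]]$ is injective, and the diagonal characters take values in $\cO[[T]]$.
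\end{proposition}

\begin{proof}
Put $B=\cO[[T]]$. Let $\Psi_{1} \colon G_{K} \to B^{\times}$ be the lift of $\bar{\psi}$, unramified outside $p\ell_{0}\ell_{1}$, which together with $\Psi_{3}=\Psi_{1}^{-c}$ satisfies the following: $\Psi_{1}=\cyc^{a}$ on inertia at $\p$, and
\[
\Psi_{3}(\gamma_{p})=(1+p)^{-b}(1+T), \quad \Psi_{1}(\gamma_{0})=\zeta_{1}, \quad \Psi_{3}(\gamma_{0})=\zeta_{3}, \quad \Psi_{1}(\gamma_{1})=\zeta .
\]

We first work in the lower triangular subgroup of $\mathcal{G}$ modulo its $(3,1)$-entry. We lift $\bar{\rho}_{1}$ to $B$ with these outer characters. The unknowns are the middle character $\Psi_{2}$ and the subdiagonal cocycle $x$. We require that $\Psi_{2}$ be unramified at $p$, that $\Psi_{2}(\gamma_{0})=\zeta_{2}$, and that $x$ vanish on $D_{p}$ and $D_{\ell_{1}}$. These conditions are smooth. The module governing the problem is $\mathfrak{n}_{x_{0}}$ with $\Lambda=0$, and its dual Selmer group vanishes by the proof of Proposition \ref{TW}. So the lift exists by (Ob).

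Now replace $x$ by $tx$ over $B[[t]]$. We look for a $(3,1)$-entry which lifts that of $\bar{\rho}_{0}$, vanishes on $D_{p}$, is unramified at $Q$ and equals $1$ at $\gamma_{0}$. By the choice of $\beta$, such an entry is unique when it exists. Hence there is a largest quotient $B[[t]]/\mathfrak{a}$ over which it exists, and we obtain a map $R \to B[[t]]/\mathfrak{a}$. Let $\rho$ be the corresponding representation.

By (Ob) and Lemma \ref{Tate}, the only obstruction to lifting this entry is the local one in the line $H^{2}(\Q_{\ell_{0}},\g_{-2})$. So $\mathfrak{a}$ is principal, and $\dim B[[t]]/\mathfrak{a} \geq 2$. The commutation of $\rho(\phi_{0})$ and $\rho(\gamma_{0})$ gives
\begin{equation}\label{commute}
\Psi_{1}(\phi_{0})-\Psi_{3}(\phi_{0})=(\zeta_{1}-\zeta_{3})\,\rho(\phi_{0})_{31}.
\end{equation}
By Lemma \ref{delta}, this shows that $T$ is divisible by $\varpi$ in $B[[t]]/\mathfrak{a}$. That ring is therefore a quotient of $\cO[[t]]$, and comparing dimensions we see that it equals $\cO[[t]]$.

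Modulo $\varpi$ we have $T=0$, and uniqueness gives $\rho \equiv \exp(tx_{0}+\beta+t^{2}\beta_{1})\,\bar{r}$. In particular, $\rho$ is not block diagonal. Since $\beta_{1}(\phi_{0}) \neq 0$, the series $\rho(\phi_{0})_{31}$ is not constant. By \eqref{commute}, the image of $B$ in $\cO[[t]]$ is not contained in $\cO$. If $B \to \cO[[t]]$ had a kernel, this image would be finite over $\cO$, hence equal to $\cO$. So the map is injective.
\end{proof}

\section{Automorphy of the main component}\label{5}

\subsection{Modules of automorphic forms}

The group $G$ is compact at infinity and quasi-split at all finite places. We consider only automorphic representations $\pi$ of infinitesimal character $(a,0,-b)$. We use Rogawski's classification and base change \cite[Chapters 13--14]{Ro}, together with the following facts. Each $\pi$ has a semisimple conjugate self-dual Galois representation $\rho_{\pi} \colon G_{K} \to \GL_{3}(\overline{\Q}_{p})$, and there are two cases.

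\begin{itemize}
\item If $\pi$ belongs to a nontempered packet, then $\rho_{\pi}$ contains two characters with ratio $\cyc$. This cannot happen when $\bar{\rho}_{\pi}^{\,\mathrm{ss}} \cong \bar{r}|_{G_{K}}$.
\item Otherwise $\rho_{\pi}$ is de Rham, and at every finite place it corresponds to the base change of $\pi$ \cite{Ca1,Ca2}. Moreover, it extends to a $\mathcal{G}$-valued representation of $G_{\Q}$ \cite{BC2}.
\end{itemize}

We identify $\overline{\Q}_{p}$ with $\mathbb{C}$ so that the Hodge--Tate weights at $\p$ are $a,0,-b$. We identify $G(\Q_{p})$ with $\GL_{3}(\Q_{p})$ so that the last diagonal entry corresponds to $-b$.

Consider algebraic modular forms of this weight with coefficients in $\cO$, of the following level.
\begin{itemize}
\item At $D$, $\ell_{0}$ and $\ell_{1}$, take an Iwahori subgroup.
\item At $p$ and at $v \in Q_{N}$, take the matrices whose last row is congruent to $(0,0,*)$ modulo $p^{N+1}$ and modulo $v$, respectively. The last entry defines a quotient $\Z/p^{N}$ of each of these groups, and we pass to the kernel.
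\item At all other primes, take a hyperspecial subgroup.
\end{itemize}
The diamond operators make this space a module over $S_{N}=\cO[(\Z/p^{N})^{s+1}]$. Localize it at the maximal ideal of the unramified Hecke algebra given by $\bar{r}$. Take the ordinary part for the normalized operator $\diag(p,p,1)$. At $v \in Q_{N}$, take the part where the Frobenius eigenvalue attached to the last entry reduces to $1$, as in \cite[3.1--3.4]{CHT}. Call the result $M_{N}$.

We need two variants. The module $M_{N}^{\circ}$ has hyperspecial level at $\ell_{0}$ and $\ell_{1}$. In the module $M_{N}^{\theta}$, the Iwahori subgroups at $\ell_{0}$ and $\ell_{1}$ act through characters of order $p$ of their finite tori, chosen so that the corresponding parameters send $\gamma_{i}$ to $\diag(\zeta,1,\zeta^{-1})$. As these characters are trivial modulo $\varpi$, we have $M_{N}^{\theta}/\varpi \cong M_{N}/\varpi$.

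\begin{lemma}\label{modules}
The following assertions hold.
\begin{enumerate}
\item If $\pi$ contributes to one of these modules, then $\rho_{\pi}$ factors through $\Gamma_{N}$ and satisfies $(\mathrm{L}_{p})$ and $(\mathrm{L}_{Q})$. Suitable generators of the diamond group act by $1+T$ and $1+\tau_{v}$. In the case of $M_{N}^{\theta}$, the eigenvalues of $\rho_{\pi}(\gamma_{0})$ and $\rho_{\pi}(\gamma_{1})$ are $\zeta,1,\zeta^{-1}$.
\item Each of the three modules is free over $S_{N}$, of rank independent of $N$.
\item If some $M_{N}^{\circ}$ is nonzero, then the conclusion of Theorem \ref{thm:cong} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Condition (3) of Definition \ref{admissible} and the tame relation show that $\rho_{\pi}$ is unramified at $\mathfrak{d}$. At $\ell_{0}$ and $\ell_{1}$, a representation containing our character is a principal series with the stated inertial parameter.

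Let $v=p$ or $v \in Q_{N}$. The Jacquet module of $\pi_{v}$ for $\GL_{2} \times \GL_{1}$ has a constituent $\pi' \otimes \mu$, where $\pi'$ is unramified and $\mu$ gives the diamond character and the chosen eigenvalue. If $v \in Q_{N}$, the eigenvalue of $\mu$ reduces to $1$, and those of $\pi'$ do not. Since $v \equiv 1 \bmod p$, the representation induced from $\pi' \otimes \mu$ is irreducible. This gives $(\mathrm{L}_{Q})$.

If $v=p$, ordinarity says that $\mu$ has the slope of $\cyc^{-b}$. By weak admissibility, the slopes of $\pi'$ lie between those of $1$ and $\cyc^{a}$. As $b \geq 2$, the induced representation is again irreducible. The part belonging to $\pi'$ is then weakly admissible, so it gives a crystalline subrepresentation with weights $a$ and $0$. Its reduction is reducible and $a<p-1$, so it is ordinary by Fontaine--Laffaille theory. This gives $(\mathrm{L}_{p})$.

(2), (3) Since $p>7$, the group $G(\Q)$ has no element of order $p$. Hence each module is free over $S_{N}$, and its coinvariants are the forms with trivial diamond action. By Hida's control theorem (cf.\ \cite{Hi}, \cite[Section 2]{Ge}), their ordinary part does not depend on the exponent $N+1$ at $p$. By the proof of (1), a contributing $\pi$ with trivial diamond character is unramified at $p$ and at $Q_{N}$, and at each $v \in Q_{N}$ we have selected a line in $\pi_{v}$. Both assertions follow.
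\end{proof}

By Chebotarev's theorem, $P$ acts on these modules through Hecke operators. Let $e$ and $e'$ be the idempotents of the hyperspecial and of the other maximal compact subgroup containing our Iwahori subgroup at $\ell_{1}$. They act on $M_{N}$, because the indices $\ell_{1}^{3}+1$ and $\ell_{1}+1$ are prime to $p$.

Choose bases, and pass to a subsequence along which the matrices of all these operators and the isomorphisms modulo $\varpi$ converge. We obtain $P$-modules $M$ and $M^{\theta}$, finite and free over $S$, with
\begin{equation}\label{modp}
M/\varpi \cong M^{\theta}/\varpi .
\end{equation}
The action of $S$ factors through $P$. Consequently, every irreducible component of $\Supp_{P} M^{\theta}$ has dimension $s+2$.

Let $\xi_{\tau} \colon \Gamma_{K} \to \F_{p}[[\tau]]^{\times}$ be the universal pro-$p$ character which is unramified outside $Q$ and satisfies $\xi_{\tau}\xi_{\tau}^{c}=1$. Let $\mathfrak{e}$ be the kernel of the surjection $P \to \F_{p}[[\tau]]$ given by $\bar{\psi}+\xi_{\tau}+\bar{\psi}^{-c}$. It contains $\varpi$ and $\delta_{1}$.

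\begin{lemma}\label{endoscopic}
The prime $\mathfrak{e}$ lies in the support of $eM$.
\end{lemma}

\begin{proof}
Let $d_{K}$ be the conductor of $\eta$. We have $p>n+2$ and $\eta(\ell_{0})\ell_{0}^{n+1} \equiv 1 \bmod p$. Under these conditions, Billerey and Menares \cite[Theorems 1 and 2]{BM} show that $1 \oplus \eta\cyc^{n}$ modulo $p$ arises from a cuspidal newform $f$ of weight $n+1$, character $\eta$, and level $d_{K}$ or $d_{K}\ell_{0}$. The shape of this residual representation shows that $f$ is ordinary and does not have complex multiplication by $K$.

Put $\rho_{2}=\rho_{f}|_{G_{K}} \otimes \psi^{-c}$. It is irreducible, conjugate self-dual and unramified at $\mathfrak{d}$. It has weights $a,-b$ at $\p$ and semisimplified reduction $\bar{\psi} \oplus \bar{\psi}^{-c}$.

Let $\xi$ be a character of order dividing $p^{N}$, unramified outside $Q_{N}$, with $\xi\xi^{c}=1$. Then $\rho_{2} \oplus \xi$ defines a tempered endoscopic packet of $G$. Take the member which is generic at all finite places. By the multiplicity formula \cite[14.6]{Ro}, it is automorphic if the archimedean character of the component group is trivial on the element attached to $\rho_{2}$. For the compact group, this character is $-1$ on the element attached to any two adjacent weights. It is therefore $+1$ on the element attached to the outer weights $a$ and $-b$, as required. (Examples of these lifts appear in \cite[Table 2]{Lo}.) The resulting $\pi$ contributes to $eM_{N}$.

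Now suppose that $h \in P$ kills $eM$. Its characteristic polynomial on $eM_{N}$ over $S_{N}$ tends to $X^{r}$, where $r$ is the rank. This polynomial kills the value of $h$ at $\rho_{2} \oplus \xi$ for every $\xi$, hence also its value in the group ring which interpolates the $\xi$. Reducing the coefficients and letting $N \to \infty$, we obtain $h^{r}=0$ in $\F_{p}[[\tau]]$. Thus $h \in \mathfrak{e}$.
\end{proof}

\subsection{From pseudocharacters to deformations}

For a prime $\q$ of $P$, let $\rho_{\q}$ be the associated semisimple representation over an algebraic closure $\Omega$ of the fraction field of $P/\q$. We write it in a basis adapted to $\iota_{1},\iota_{2},\iota_{3}$.

Suppose that $\q \in \Supp M^{\theta}$. A semisimple representation kills an element $h$ of the group algebra exactly when $\tr(hh')=0$ for all $h'$, and such trace identities pass from the $\rho_{\pi}$ to $\rho_{\q}$. Each local condition prescribes a characteristic polynomial or the vanishing of elements $\iota_{i}h\iota_{i'}$. Hence $\rho_{\q}$ factors through $\Gamma_{K}$, is conjugate self-dual, and satisfies the four local conditions for some ordering $(\zeta_{1},\zeta_{2},\zeta_{3})$. In the same way, it inherits from the $\mathcal{G}$-valued $\rho_{\pi}$ the identity
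\begin{equation}\label{sign}
\rho_{\q}(c\gamma^{-1}c)_{31}=\rho_{\q}(\gamma)_{31} \qquad (\gamma \in \Gamma_{K}).
\end{equation}

\begin{lemma}\label{lattice}
Let $\q \in \Supp M^{\theta}$ be contained in $\mathfrak{e}$, and assume that $\rho_{\q}$ is not a sum of characters. Then, for a suitable ordering of the $\zeta_{i}$, there is a prime $\mathfrak{Q}$ of $R$ above $\q$ with $\dim R/\mathfrak{Q} \geq \dim P/\q$. It contains $\uu$ if and only if $\rho_{\q}$ is reducible.
\end{lemma}

\begin{proof}
By conjugate self-duality, $\rho_{\q}$ is either irreducible or block diagonal with irreducible outer block. There is a diagonal matrix $h$ such that $\rho_{\q}(c\gamma c)$ is the conjugate of $\rho_{\q}(\gamma)$ by $hj$, and \eqref{sign} gives $h_{11}=h_{33}$. After a diagonal conjugation we have $h=1$, so $\rho_{\q}$ extends to a normalized representation $\Gamma \to \mathcal{G}(\Omega)$. We are still free to conjugate by $\diag(z,1,z^{-1})$.

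Put $C=P/\q$, and let $B_{i} \subset \Omega$ be the $C$-module spanned by the entries belonging to $\g_{i}$. The diagonal entries lie in $C$. Inserting the idempotents $\iota_{i}$ into products and traces, we find
\[
B_{\pm 1}^{2} \subset B_{\pm 2}, \qquad B_{1}B_{-1}+B_{2}B_{-2} \subset \mathfrak{e}/\q .
\]
In particular, the $B_{i}$ are finitely generated.

Choose a valuation ring of $\Omega$ dominating $C_{\mathfrak{e}}$. Choose $z$ so that $B_{-1}$ and $B_{-2}$ are integral and one of them contains a unit. The inclusions above put $B_{1}$ and $B_{2}$ in the maximal ideal. The reduction of $\rho_{\q}$ is then lower triangular but not diagonal, with characters $\bar{\psi}, \xi_{\tau}, \bar{\psi}^{-c}$. It is diagonal on $D_{p}$.

We claim that its subdiagonal entries vanish. The cocycles in the $\xi_{\tau}$-twist of $\g_{-1}$ which vanish on $D_{p}$ are the solutions of a finite linear system over $\F_{p}[[\tau]]$. Consider the projective scheme of nonzero solutions, and put $d=\dim H_{k^{2}}(\g_{-1})$. By Proposition \ref{TW} and \eqref{Euler}, its tangent space at each closed point has dimension $(d-1)+(s-d)<s$. So this scheme does not dominate $\Spec \F_{p}[[\tau]]$, which proves the claim.

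The $(3,1)$-entry of the reduction is now given by a nonzero multiple of $\beta$. After conjugating by a unit, we have $\rho_{\q}(\gamma_{0})_{31}=1$, and the reduction is $\bar{\rho}_{0}$ with middle character $\xi_{\tau}$. Thus the finitely generated $C$-domain $C'=C[B_{\pm 1},B_{\pm 2}]$ maps onto $\F_{p}[[\tau]]$. It therefore has a maximal ideal, with residue field $\F_{p}$, at which $\rho_{\q}$ reduces to $\bar{\rho}_{0}$.

The completion $\widehat{C'}$ at this ideal is a quotient of $R$, since it is topologically generated by matrix entries. The dimension formula for the universally catenary ring $C$ gives $\dim \widehat{C'} \geq \dim C$. Let $\mathfrak{Q}$ be the preimage in $R$ of a minimal prime of $\widehat{C'}$ of maximal dimension. By flatness $C'$ embeds into $R/\mathfrak{Q}$, and the assertions follow.
\end{proof}

\subsection{Raising the level at $\ell_{1}$}

\begin{proposition}\label{automorphic}
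For a suitable ordering of the $\zeta_{i}$, every prime of $R$ not containing $\uu$ lies above a point of $\Supp M^{\theta}$.
\end{proposition}

\begin{proof}
We begin with Ihara's lemma at $\ell=\ell_{1}$. The reduction $\overline{M}$ of $M$ modulo the maximal ideal of $S$ is a summand of a space of mod $p$ forms. An element of $e\overline{M} \cap e'\overline{M}$ is invariant under $G(\Q_{\ell})$, so by strong approximation it factors through the determinant. The Hecke eigenvalues of such forms come from twists of $\cyc \oplus 1 \oplus \cyc^{-1}$, and $\bar{r}$ is not of this shape. Hence $e\overline{M} \oplus e'\overline{M} \to \overline{M}$ is injective. The same argument for the dual coefficient module shows that $\overline{M} \to e\overline{M} \oplus e'\overline{M}$ is surjective. It follows that
\[
M^{\mathrm{St}} \coloneqq M/(eM+e'M)
\]
is free over $S$, and that $M \to eM \oplus e'M$ is surjective.

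Consider an unramified principal series of $G(\Q_{\ell})$ whose base change has parameters $z,1,z^{-1}$. The sum over the vertices at distance two in the tree acts on the spherical vector by $\ell^{2}(z+z^{-1})+\ell-1$. So the central element $(e-e')^{2}$ of the Iwahori--Hecke algebra acts by
\[
\frac{\ell^{2}(\ell^{2}+\ell^{-2}-z-z^{-1})}{(\ell^{3}+1)(\ell+1)}.
\]
Therefore, on each $M_{N}$ and on $M$, we have
\begin{equation}\label{central}
(e-e')^{2}=-\frac{\ell^{2}}{(\ell^{3}+1)(\ell+1)}\,\delta_{1}.
\end{equation}
In particular, $\delta_{1}$ kills $M^{\mathrm{St}}$. The map $e(1-e') \colon M \to eM$ is surjective, kills $e'M$, and equals $(e-e')^{2}$ on $eM$. So $M^{\mathrm{St}}$ surjects onto $eM/\delta_{1}eM$.

By Lemma \ref{endoscopic}, we get $\mathfrak{e} \in \Supp(M^{\mathrm{St}}/\varpi)$. Let $\q_{1} \subset \mathfrak{e}$ be a minimal prime of this support. By freeness, $\F_{p}[[T,\tau]] \to P/\q_{1}$ is finite and injective. Moreover $\delta_{1} \in \q_{1}$, and $\q_{1} \in \Supp M^{\theta}$ by \eqref{modp}.

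We claim that $\rho_{\q_{1}}$ is irreducible. It is not a sum of characters, by Lemma \ref{delta}. If it were reducible, Lemma \ref{lattice} would give $\dim R/(\varpi,\uu,\delta_{1}) \geq s+1$. But Lemma \ref{presentation} shows that
\[
R/(\varpi,\uu)=\F_{p}[[\Phi^{0},\Sigma^{0},\tau]]/(\Sigma^{0})^{2},
\]
and in this ring $\delta_{1}$ is a unit multiple of $(\Phi^{0})^{2}$. The dimension in question is thus $s$, which proves the claim.

Let $\q_{0} \subset \q_{1}$ be a minimal prime of $\Supp M^{\theta}$. Then $\rho_{\q_{0}}$ is irreducible and $\dim P/\q_{0}=s+2$. Lemma \ref{lattice} gives a prime $\mathfrak{Q}$ above $\q_{0}$ which does not contain $\uu$ and has $\dim R/\mathfrak{Q} \geq s+2$. It must be the generic point of the closed subset in Proposition \ref{irreducible}. Hence every prime not containing $\uu$ contains $\mathfrak{Q}$.
\end{proof}

\section{Surjectivity of elliptic Soul\'e characters}\label{6}

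\begin{proof}[Proof of Theorem \ref{thm:cong}]
Order the $\zeta_{i}$ as in Proposition \ref{automorphic}, and take the map $R \to \cO[[t]]$ of Proposition \ref{family}. The kernel of $P \to \cO[[t]]$ lies in $\Supp M^{\theta}$. This map factors through the subring $\cO[[T]]$. Therefore the kernel $\q$ of
\[
P \to \cO[[T]] \to \F_{p}[[T]]
\]
also lies in $\Supp M^{\theta}$. By \eqref{modp} we have $\q \in \Supp M$, and by Lemma \ref{delta} we have $\delta_{0}\delta_{1} \notin \q$. So $\delta_{0}\delta_{1}$ does not kill $M$. Hence, for some $N$, there is a $\pi$ contributing to $M_{N}$ on which both $\delta_{0}$ and $\delta_{1}$ are nonzero.

The component $\pi_{\ell_{0}}$ is a subquotient of an unramified principal series, which is irreducible because $\delta_{0} \neq 0$. So $\pi_{\ell_{0}}$ is unramified. If $e$ were zero on $\pi_{\ell_{1}}$, then \eqref{central} would show that the idempotent $e'$ acts by a nonzero scalar of positive valuation, which is impossible. So $\pi_{\ell_{1}}$ is unramified too. Thus $M_{N}^{\circ} \neq 0$, and we conclude by Lemma \ref{modules} (3).
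\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $p$, the three assertions are equivalent by Proposition \ref{criterion}. If $m_{1}=m_{2}$, the third one holds for large $p$ by Theorem \ref{Ktheory}. Otherwise, after interchanging $\p$ and $\bar{\p}$, we may write $\m=(a+1,b+1)$ with $1 \leq a<b$.

The automorphic representations of $G$ with the weight and level of Theorem \ref{thm:cong} form a finite set which does not depend on $p$. Fix a prime $\mathfrak{l}=(\lambda)$ of $K$ lying above a split rational prime $l$. For $\pi$ in this set, let $H_{\pi}(X)$ be the Satake polynomial at $\mathfrak{l}$. Its coefficients are algebraic, and its roots have absolute value at most $l$ because $\pi$ is unitary. On the other hand,
\[
\lvert \lambda^{a}\bar{\lambda}^{b} \rvert=l^{n/2} \geq l^{2}.
\]
Hence the algebraic number $\prod_{\pi} H_{\pi}(\lambda^{a}\bar{\lambda}^{b})\,H_{\pi}(\lambda^{b}\bar{\lambda}^{a})$ is nonzero.

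Suppose that $p \neq l$ is admissible and that $\kappa_{\m}$ is not surjective. We have $\psi(\mathrm{Frob}_{\mathfrak{l}})=\lambda^{a}\bar{\lambda}^{b}$ in $K_{\p}$. By Theorem \ref{thm:cong}, one of the factors of this product is divisible by a prime above $p$. This can happen for only finitely many $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} F. Bars, \emph{On Jannsen's conjecture for Hecke characters of imaginary quadratic fields}, arXiv:math/0703882.

\bibitem{BC1} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem{BC2} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. \textbf{147} (2011).

\bibitem{BG} J. Bella\"iche and P. Graftieaux, \emph{Augmentation du niveau pour $U(3)$}, Amer. J. Math. \textbf{128} (2006).

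\bibitem{BM} N. Billerey and R. Menares, \emph{Strong modularity of reducible Galois representations}, Trans. Amer. Math. Soc. \textbf{370} (2018), arXiv:1604.01173.

\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem{Ca1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem{Ca2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014).

\bibitem{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in: Automorphic forms and Galois representations, Vol.~1, Cambridge Univ. Press, 2014.

\bibitem{Cl} L. Clozel, \emph{On Ribet's level-raising for $U(3)$}, Amer. J. Math. \textbf{122} (2000).

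\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem{Ge} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. \textbf{373} (2019).

\bibitem{GI} Y. Goto and S. Ishii, \emph{CM elliptic analogue of the Coleman--Ihara formula}, arXiv:2610.21052.

\bibitem{Hi} H. Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\mathrm{SL}(n)$}, Bull. Soc. Math. France \textbf{123} (1995).

\bibitem{IS} H. Ichimura and K. Sakaguchi, \emph{The non-vanishing of a certain Kummer character $\chi_{m}$ (after C. Soul\'e), and some related topics}, Adv. Stud. Pure Math. \textbf{12} (1987).

\bibitem{Is} S. Ishii, \emph{On Kummer characters arising from Galois actions on the pro-$p$ fundamental groups of once-punctured CM elliptic curves}, arXiv:2312.04175.

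\bibitem{IG} S. Ishii and Y. Goto, \emph{On factorizations of certain Kummer characters associated to once-punctured elliptic curves with complex multiplication}, arXiv:2412.18846.

\bibitem{Ja} U. Jannsen, \emph{On the $l$-adic cohomology of varieties over number fields and its Galois cohomology}, in: Galois groups over $\Q$, Springer, 1989.

\bibitem{Ki} M. Kisin, \emph{Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. \textbf{178} (2009).

\bibitem{Ku} M. Kurihara, \emph{Some remarks on conjectures about cyclotomic fields and $K$-groups of $\Z$}, Compositio Math. \textbf{81} (1992).

\bibitem{Lo} D. Loeffler, \emph{Explicit calculations of automorphic forms for definite unitary groups}, arXiv:0801.3176.

\bibitem{Na} H. Nakamura, \emph{On exterior Galois representations associated with open elliptic curves}, J. Math. Sci. Univ. Tokyo \textbf{2} (1995).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

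\bibitem{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, arXiv:1912.11265.

\bibitem{Qu} D. Quillen, \emph{Finite generation of the groups $K_{i}$ of rings of algebraic integers}, Lecture Notes in Math. \textbf{341} (1973).

\bibitem{Ri} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_{p})$}, Invent. Math. \textbf{34} (1976).

\bibitem{Ro} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Stud. \textbf{123}, 1990.

\bibitem{Ru} K. Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991).

\bibitem{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES \textbf{89} (1999).

\bibitem{So1} C. Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979).

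\bibitem{So2} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. \textbf{517} (1999).

\bibitem{Ta} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES \textbf{108} (2008).

\end{thebibliography}

\end{document}
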